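\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,bm,enumitem}
\usepackage[margin=28mm]{geometry}
\newcommand{\R}{\mathbb R}\newcommand{\T}{\mathbb T}\newcommand{\A}{\mathcal A}\newcommand{\Y}{\mathbb Y}
\newcommand{\eps}{\varepsilon}\newcommand{\pd}{\partial}\newcommand{\vt}{\vartheta}
\newcommand{\bu}{\bm u}\newcommand{\bv}{\bm v}\newcommand{\bo}{\bm\omega}\newcommand{\bz}{\bm\zeta}
\newcommand{\bs}{\bm s}\newcommand{\bS}{\bm S}\newcommand{\bc}{\bm c}\newcommand{\bG}{\bm G}
\newcommand{\D}{\mathrm D}\newcommand{\W}{\mathrm W}\newcommand{\Lz}{\langle\pd_z\rangle}
\DeclareMathOperator{\dv}{div}\DeclareMathOperator{\curl}{curl}\DeclareMathOperator{\Ext}{Ext}
\newtheorem{thm}{Theorem}[section]\newtheorem{lem}[thm]{Lemma}
\newtheorem{remark}{Remark}[section]\newtheorem{defn}{Definition}[section]\newtheorem{assump}{Assumption}[section]
\numberwithin{equation}{section}
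\title{On Cox's law for curved moving contact lines in a three-dimensional phase field model for micropolar and Newtonian fluids}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We derive Cox's law for the dynamic contact angle rigorously from a Navier--Stokes--Cahn--Hilliard system in three spatial dimensions. The fluids may be Newtonian or micropolar, have arbitrary viscosities, and adhere to the moving walls of a channel with patterned wettability. For interfacial thickness $\eps\to0$, mobility $m=\eps^\alpha$ with $0<\alpha<1$, and wall speeds of order $1/|\log\eps|$, we construct steady menisci whose slope obeys Cox's law at all distances from the wall between $\sqrt m$ and the channel width. The contact lines may be curved, and neither the angles nor their deviation from Young's angle need be small. The law involves the local normal speed of the contact line, and for a micropolar fluid the relevant viscosity is the sum of the shear and micro-rotation viscosities.
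\end{abstract}

\section{Introduction}
When the interface between two viscous fluids slides along a solid, the no-slip condition leads to infinite dissipation \cite{HS}. A mechanism that removes this singularity below a small length $\ell$ leaves a logarithm behind. By matched asymptotic expansions, Voinov \cite{Voinov} and Cox \cite{Cox} predicted that the angle $\theta(y)$ of the interface at distance $y$ from the wall satisfies
\begin{equation}\label{cox}
g(\theta(y))\approx g(\theta^Y)+\frac{V_n}{\sigma}\log\frac y\ell .
\end{equation}
Here $\theta^Y$ is Young's angle, $\sigma$ is the surface tension, $V_n$ is the speed of the contact line normal to itself, and $g$ is an explicit function depending on the viscosities. This is the basic quantitative law of wetting hydrodynamics, and models of moving contact lines are routinely tested against it.

We prove \eqref{cox} for steady states of the phase field model for micropolar mixtures of Chan, Hao, Lam and Stinner \cite{CHLS}, taken with a common density $\rho\ge0$ and a constant mobility $m$:
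\begin{subequations}\label{model}
\begin{align}
\dv\bu&=0,\qquad \bu\cdot\nabla\phi=m\Delta\mu,\qquad \mu=\eps^{-1}F'(\phi)-\eps\Delta\phi,\\
\rho(\bu\cdot\nabla)\bu&=-\nabla p+\mu\nabla\phi+\dv(2\eta\D\bu+2\eta_r\W\bu)+2\curl(\eta_r\bo),\\
\rho(\bu\cdot\nabla)\bo&=\dv\big(c_0(\dv\bo)\mathbb I+2c_d\D\bo+2c_a\W\bo\big)+2\eta_r(\curl\bu-2\bo).
\end{align}
\end{subequations}
The unknowns are the velocity $\bu$, pressure $p$, micro-rotation $\bo$, phase field $\phi$ and chemical potential $\mu$. The symbols $\D$ and $\W$ denote the symmetric and skew gradients, and all viscosities depend on $\phi$. The choice $\eta_r=0$, $\bo=\bm0$ gives the usual Newtonian model. The potential is $F=\frac12B^2$, with wells at $\pm b$.

We work in the frame of the meniscus, in the channel
\[
\Omega=(-R,R)\times D,\qquad D=(0,1)\times\T,\qquad \T=\R/2\pi\mathbb Z,
\]
with coordinates $(x,y,z)$. For $j=0,1$ the wall $\Gamma_j=\{y=j\}$ has velocity $V_j\bm e_1$ and Young's angle $\theta^Y_j(z)$. We impose
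\begin{subequations}\label{bc}
\begin{alignat}{2}
&\bu=u_E(y)\bm e_1,\quad\bo=\bm0,\quad\pd_{\bm\nu}\mu=0&&\quad\text{on }\pd\Omega,\\
&\eps\pd_{\bm\nu}\phi=\cos\theta_j^Y(z)B(\phi)\ \text{ on }\Gamma_j,\qquad\phi=\pm b&&\quad\text{on }\{x=\pm R\},
\end{alignat}
\end{subequations}
where $u_E=\frac{d}{dy}[V_0y(1-y)^2-V_1y^2(1-y)]$ is the Couette--Poiseuille profile with zero flux and $u_E(j)=V_j$. These are the no-slip wetting conditions of Jacqmin \cite{Jacqmin}. They correspond to infinite friction, instantaneous wall relaxation and no surface diffusion in the generalized Navier conditions of \cite{CHLS,QWS}. The contact line can then move only by Cahn--Hilliard diffusion. Computations and scaling arguments \cite{YZF,KHF} indicate that \eqref{cox} should hold with $\ell$ proportional to $\sqrt m$.

For phase field models with contact lines, global weak solutions were obtained in \cite{GGM,GGW,CHLS}. These results give no information on the contact angle. For sharp interfaces with a fixed slip length we refer to \cite{Soc,Sol} for steady flows, to \cite{GT,GTY} for stability of equilibria, and to \cite{GKLMS} for well-posedness in a wedge. They do not address the limit $\ell\to0$, in which \eqref{cox} arises. The published rigorous results on \eqref{cox} that we know of concern the thin-film equation on a line, and hence small angles and a straight contact line: see \cite{GGO,GW} for travelling waves and \cite{GO,DM} for spreading droplets.

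Our aim is to establish \eqref{cox} for the full equations in three dimensions. The macroscopic meniscus is then a surface of constant mean curvature on which Cox's law is a nonlinear oblique boundary condition. Theorem \ref{thm:main} shows that every smooth graph solving this problem is the limit of steady solutions of \eqref{model}--\eqref{bc}, and that \eqref{cox} holds for these solutions across the whole range of scales.

The main obstacle is that the dissipation controls the slope of the interface only in $H^{1/2}$, which on a surface is far from a pointwise bound. We regard all unknowns as functions of the two variables across the contact line, with values in the algebra $H^1(\T)$ of functions along it. The pointwise bound then fails only by a logarithm. A slowly varying weight recovers this logarithm, and an integrating factor handles the effect of the viscous force, which accumulates to order one. The diffuse layer is treated by a Lyapunov--Schmidt reduction in the tradition of \cite{PR}. We combine it with the first order factorisation of the Ginzburg--Landau energy that also underlies \cite{FLS,HM}.

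The paper is organised as follows. Section \ref{sec:limit} describes the wedge flow and the limit problem. Section \ref{sec:exist} states the main theorem and proves it by a fixed point argument.

\section{Derivation of the limit problem}\label{sec:limit}
\paragraph{Notation and convention.} As in \cite{CHLS}, $(\nabla\bv)_{ik}=\pd_iv_k$ and $(\dv\Sigma)_k=\pd_i\Sigma_{ik}$. We write $\nabla'=(\pd_y,\pd_z)$, $y_0=y$, $y_1=1-y$ and $d=\min(y_0,y_1)$. A vector $\bm a\in\R^2$ is identified with $(0,\bm a)\in\R^3$. Interfaces are graphs $x=h(y,z)$, with the phase $+b$ in $\{x>h\}$. For a slope $\bs\in\R^2$ put
\[
\bc(\bs)=\frac{\bs}{\sqrt{1+|\bs|^2}},\qquad\cos\theta_j(\bs)=(-1)^jc_1(\bs),\qquad N_{\bs}=(1,-\bs).
\]
Thus $\theta_j(\bs)\in(0,\pi)$ is the angle with $\Gamma_j$, measured through the phase $+b$.

\subsection{Flow in a wedge}
We adapt the flow of \cite{HS,Cox} to the non-symmetric stress. Use polar coordinates $(\varrho,\beta)$ in a half-plane whose boundary slides with unit speed, and let the phase $+b$ fill $0<\beta<\theta$. Let $\bar\eta$ equal $\bar\eta_\pm=\eta(\pm b)+\eta_r(\pm b)$ in the two sectors, and define
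\[
\mathcal C(\theta)=\min\Big\{\int_0^\pi\bar\eta(f''+f)^2d\beta:\ f\in H^2,\ f(0)=f(\theta)=f(\pi)=0,\ f'(0)=1=-f'(\pi)\Big\}.
\]
The minimiser is unique, and is smooth in $(\beta,\theta)$ on either side of $\beta=\theta$. The function $t=\bar\eta(f''+f)$ is continuous and solves $t''+t=0$ for $\beta\ne\theta$.

Set $\bu=f'\bm e_\varrho-f\bm e_\beta$ and $p=-t'/\varrho$. Then $\nabla\bu=\varrho^{-1}(f''+f)\bm e_\beta\otimes\bm e_\varrho$. Hence $\Sigma=2\eta\D\bu+2\eta_r\W\bu-p\mathbb I$ is divergence free in each sector, and $\bm e_\beta\cdot\Sigma=(t\bm e_\varrho+t'\bm e_\beta)/\varrho$. Multiplying $t''+t=0$ by $f$ and by $\sin\beta$ gives
\[
\mathcal C(\theta)=-t(0)-t(\pi)=-\big(t'(\theta+)-t'(\theta-)\big)\sin\theta .
\]
So the jump in traction is normal to the interface and has size $\mathcal C(\theta)/y$. We define
\begin{equation}\label{g}
g(\theta)=\int_0^\theta\frac{\sin\beta}{\mathcal C(\beta)}\,d\beta .
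\end{equation}
With $\theta_+=\theta$, $\theta_-=\pi-\theta$ and $\Delta_\pm=\theta_\pm^2-\sin^2\theta$, an elementary minimisation yields
\[
\mathcal C(\theta)=\frac{2\sin^2\theta\,\big[\bar\eta_+^2\Delta_-+\bar\eta_-^2\Delta_++2\bar\eta_+\bar\eta_-(\theta_+\theta_-+\sin^2\theta)\big]}{\bar\eta_+(\theta_+-\sin\theta\cos\theta)\Delta_-+\bar\eta_-(\theta_-+\sin\theta\cos\theta)\Delta_+}.
\]
Thus $g$ is Cox's function with $\eta$ replaced by $\eta+\eta_r$.

Now consider the plane $x=\bs\cdot(y,z)$ in three dimensions. The wall velocity $\bm e_1$ has the component $(1+s_2^2)^{-1/2}$ across the contact line. Its component along the line is a rigid translation and causes no stress. In the variable $\xi=x-\bs\cdot(y,z)$ the gradient becomes $\nabla_{\bs}=\nabla-\bs\,\pd_\xi$, and we obtain the following.

\begin{lem}\label{lem:wedge}
For $j=0,1$ there are functions $\bm U_j,\Pi_j$ of $(\xi,y_j;\bs)$, homogeneous of degrees $0$ and $-1$ in $(\xi,y_j)$, and smooth in all variables on each set $\{\pm\xi\ge0,\ y_j\ge0,\ (\xi,y_j)\ne0\}$, with these properties. The field $\bm U_j$ is continuous and equals $\bm e_1$ for $y_j=0$. If $\Sigma_j$ is the stress of $(\bm U_j,\Pi_j)$, then $\nabla_{\bs}\cdot\bm U_j=0$ and $\nabla_{\bs}\cdot\Sigma_j=\bm0$ for $\xi\neq0$. At $\xi=0$,
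\[
\bm U_j\cdot N_{\bs}=0,\qquad N_{\bs}\cdot(\Sigma_j|_{0-}-\Sigma_j|_{0+})=-\frac{\mathcal F_j(\bs)}{y_j}N_{\bs},\qquad\mathcal F_j(\bs):=\frac{\mathcal C(\theta_j(\bs))}{\sqrt{1+s_2^2}}.
\]
\end{lem}

\subsection{Cox surfaces}
Let $L=\log(1+1/\ell)$ and $V_j=\sigma\kappa_j/L$ with fixed $\kappa_j\in\R$. Balancing the above force with surface tension suggests the equation
\begin{equation}\label{reduced}
\sigma\dv'\bc(\nabla'h)+\mathcal F(y,\nabla'h)=\text{const},\qquad\mathcal F(y,\bs):=\sum_{j=0,1}\frac{V_j\mathcal F_j(\bs)}{y_j+\ell}.
\end{equation}
As $\ell\to0$ the term $\mathcal F$ concentrates at the walls, where it changes the boundary condition.

\begin{defn}
A function $h_0\in C^\infty(\overline D)$ is a Cox surface if, for some constant $\Lambda_0$,
\begin{equation}\label{limit}
\sigma\dv'\bc(\nabla'h_0)=\Lambda_0\ \text{ in }D,\qquad g(\theta_j(\nabla'h_0))=g(\theta_j^Y)+\frac{\kappa_j}{\sqrt{1+(\pd_zh_0)^2}}\ \text{ at }y=j .
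\end{equation}
\end{defn}

\begin{remark}\label{rem:open}
For constant Young angles, a circular arc solves \eqref{limit} whenever $g(\theta_j^Y)+\kappa_j\in g((0,\pi))$ for both $j$. Every smooth equilibrium graph solves it with $\kappa_j=0$. Moreover, the set of smooth data $(\theta_j^Y,\kappa_j)$ that admit a Cox surface is open. Indeed, the linearisation in $(h_0,\Lambda_0)$, with $h_0$ of mean zero, is an oblique derivative problem of index zero. It is injective by Hopf's lemma, so the implicit function theorem applies in H\"older spaces.
\end{remark}

\section{Existence of steady menisci}\label{sec:exist}
\subsection{Preliminaries}
Let $O=(-R,R)\times(0,1)$ and $\A=H^1(\T)$. We view functions on $O\times\T$ and on $D$ as $\A$-valued functions on $O$ and on $(0,1)$. We write $|f|_\A$ and $|f|_0$ for the norms in $\A$ and $L^2(\T)$, $\|f\|_p$ for the $L^p$ norm of $|f|_\A$, and $\|f\|$ for the ordinary $L^2$ norm. \emph{Pointwise bounds $f=O(\cdot)$ always refer to $|f|_\A$.} We have
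\begin{equation}\label{alg}
|f_1f_2|_\A\le C|f_1|_\A|f_2|_\A,\qquad\sup_z|f|\le C|f|_0^{1/2}|f|_\A^{1/2}.
\end{equation}
The planar Sobolev, trace and Hardy inequalities apply to $|f|_0$ and to $|f|_\A$.

If the translations in $z$ act unitarily on a Hilbert space $H$, let $H^\sharp=\{f\in H:\pd_zf\in H\}$ with the graph norm. We use this notation for dual spaces too. The functional $v\mapsto\int fv$ and its $z$-derivative are both bounded by $\int|f|_\A|v|_0$. Estimates in $H^{*\sharp}$ therefore follow from pointwise bounds on $f$ and planar inequalities for $|v|_0$.

\begin{lem}\label{lem:comm}
Let $\mathcal T_t:H^\sharp\to H^{*\sharp}$, $t\in[0,1]$, be a norm continuous family, with $\mathcal T_0$ translation invariant. Suppose that each $\mathcal T_t$ extends to an isomorphism $H\to H^*$ with inverse bounded by $C_1$, and that
\begin{equation}\label{comm}
\|[\pd_z,\mathcal T_t]X\|_{H^*}\le C_1\|X\|_H^{1/2}\|X\|_{H^\sharp}^{1/2}.
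\end{equation}
Then $\mathcal T_1:H^\sharp\to H^{*\sharp}$ is invertible, with a bound depending only on $C_1$.
\end{lem}
\begin{proof}
The identity $\mathcal T_t\pd_zX=\pd_z\mathcal T_tX-[\pd_z,\mathcal T_t]X$ and Young's inequality give a uniform a priori bound. Since $\mathcal T_0$ is invertible on the $\sharp$-spaces, the method of continuity applies.
\end{proof}
By \eqref{alg}, a bilinear form of $L^2$ type whose coefficients are bounded in $\|\cdot\|_\infty$ satisfies \eqref{comm}.

Let $\Lz=(1-\pd_z^2)^{1/2}$. The squared norm of $H^{1/2}(D)$ is $\sum(i+\langle n\rangle)|\varphi_{in}|^2$, where $\varphi_{in}$ are the coefficients with respect to $\cos(i\pi y)e^{inz}$. The same sum for sine series defines $H^{1/2}_{00}(D)$, whose norm controls $\|\varphi\|_{H^{1/2}}+\|d^{-1/2}\varphi\|$. Splitting the cosine series at $i=1/\eps$, as in \cite{BG}, and using duality for the second bound, we get
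\begin{align}
\|\varphi\|_\infty&\le C|\log\eps|^{1/2}\|\varphi\|_{H^{1/2\sharp}}+C\eps^{1/2}\|\pd_y\varphi\|_2,\label{log1}\\
\|f\|_{(H^{1/2})^{*\sharp}}&\le C|\log\eps|^{1/2}\|f\|_1+C\eps^{1/2}\|f\|_2.\label{log2}
\end{align}
Finally, $\chi\in C_c^\infty(-2,2)$ is a fixed even function with $0\le\chi\le1$ and $\chi=1$ on $[-1,1]$.

\subsection{Assumptions and main result}
\begin{assump}\label{ass}\
\begin{enumerate}[label=$(\mathrm A\arabic*)$]
\item $F=\frac12B^2$, where $B$ is smooth on an open interval $I\supset[-b,b]$, $B>0$ on $(-b,b)$, $B(\pm b)=0$ and $B'(\pm b)=\mp\lambda$ with $\lambda>0$.
\item The viscosities are smooth functions on $\R$ with $\eta,c_d>0$ and $\eta_r,c_0,c_a\ge0$.
\item $m=\eps^\alpha$ for a fixed $\alpha\in(0,1)$, and $\ell=\sqrt m$.
\item $\theta_j^Y\in C^\infty(\T;(0,\pi))$, $V_j=\sigma\kappa_j/L$ with $\sigma=\int_{-b}^bB$, and $h_0$ is a Cox surface.
\end{enumerate}
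\end{assump}
Up to an additive constant, (A1) holds for the quartic and for the logarithmic potential. Let $q$ be the optimal profile, $q'=B(q)$ and $q(0)=0$. Put
\begin{multline*}
\mathcal E_\phi(\bu,\bo;\bv,\bz)=\int_\Omega2\eta\D\bu:\D\bv+\eta_r(\curl\bu-2\bo)\cdot(\curl\bv-2\bz)\\
+c_0\dv\bo\dv\bz+2c_d\D\bo:\D\bz+2c_a\W\bo:\W\bz .
\end{multline*}

\begin{defn}\label{def:weak}
A weak solution of \eqref{model}--\eqref{bc} consists of $\bu,\bo,\mu,\phi\in H^1(\Omega)$ with $\phi\in C(\overline\Omega;I)$, $\dv\bu=0$ and the Dirichlet data in \eqref{bc}, such that
\begin{subequations}
\begin{gather}
\mathcal E_\phi(\bu,\bo;\bv,\bz)=\int_\Omega\rho\,(\bu\otimes\bu:\nabla\bv+\bu\otimes\bo:\nabla\bz)+\mu\nabla\phi\cdot\bv,\label{w1}\\
\int_\Omega m\nabla\mu\cdot\nabla\psi+\psi\,\bu\cdot\nabla\phi=0,\label{w2}\\
\int_\Omega\eps^2\nabla\phi\cdot\nabla\psi+F'(\phi)\psi-\eps\sum_j\int_{\Gamma_j}\cos\theta_j^YB(\phi)\psi=\eps\int_\Omega\mu\psi\label{w3}
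\end{gather}
\end{subequations}
for all $\bv,\bz\in H^1_0$ with $\dv\bv=0$ and all $\psi\in H^1$, where in \eqref{w3} $\psi$ vanishes at $x=\pm R$.
\end{defn}

\begin{thm}\label{thm:main}
Under Assumption \ref{ass} there is $R_0$ such that for each $R\ge R_0$ there are $\eps_0,C>0$ with the following property. For $0<\eps<\eps_0$ the system \eqref{model}--\eqref{bc} has a weak solution, and there is $h\in C^1(\overline D)$ such that
\begin{equation}\label{t1}
\sup_\Omega\bigg|\phi-q\bigg(\frac{x-h}{\eps\sqrt{1+|\nabla'h|^2}}\bigg)\bigg|\le C\eps^{(1-\alpha)/4},\qquad\|h-h_0\|_{H^1(D)}\le\frac CL .
\end{equation}
Moreover, for $j=0,1$ and all $(y,z)\in\overline D$,
\begin{equation}\label{t2}
\bigg|g\big(\theta_j(\nabla'h(y,z))\big)-g(\theta_j^Y(z))-\frac{V_j\log(1+y_j/\sqrt m)}{\sigma\sqrt{1+\pd_zh(j,z)^2}}\bigg|\le C\big(y_j+L^{-1/2}\big).
\end{equation}
\end{thm}

No smallness of $\kappa_j$ or of $\nabla'h_0$ is required. The theorem does not assert uniqueness or stability, and it does not cover unequal densities or finite wall friction.

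The proof proceeds as follows.
\begin{itemize}
\item Step 1: Build an approximate interface and a convex set of states around it.
\item Step 2: For a given state, solve a linear problem for the flow and identify the force on the interface.
\item Step 3: Solve linear problems for the interface and for the diffuse profile.
\item Step 4: Find a fixed point and show that it is a weak solution.
\end{itemize}
We modify $B$ outside a neighbourhood of $[-b,b]$ so that it is smooth on $\R$ and bounded together with all its derivatives. The modification is removed at the end. We set $\tau=\sqrt\eps/\ell=\eps^{(1-\alpha)/2}$ and note that $L\simeq|\log\eps|$. A large constant $K$ will be chosen last. Constants $C$ are independent of $\eps$ and $K$, constants $C_K$ may depend on $K$, and $\eps$ is small depending on $K$.

\subsection{Approximate interface and admissible states}
Let $\Theta_j(z)=\theta_j(\nabla'h_0(j,z))$ and $J_j(z)=\sqrt{1+\pd_zh_0(j,z)^2}$. For $0\le t\le1$ define $\hat\theta_j(t,z)$ by
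\[
g(\hat\theta_j)=g(\theta_j^Y)+\frac{\kappa_j}{J_j}\,\frac{\log(1+t/\ell)}L .
\]
By \eqref{limit}, $\hat\theta_j$ lies between $\theta_j^Y$ and $\Theta_j$. Set
\[
h_*=h_0+\sum_j\chi(4y_j)J_j\int_0^{y_j}(\cot\hat\theta_j-\cot\Theta_j)\,dt,\qquad\varpi_0(y)=1+\frac1{L(d+\ell)} .
\]

\begin{lem}\label{lem:star}
We have $\theta_j(\nabla'h_*)=\theta_j^Y$ at $y=j$. Together with all their $z$-derivatives, $\nabla'h_*=O(1)$, $\pd_y\nabla'h_*=O(\varpi_0)$, and
\[
\nabla'(h_*-h_0)\quad\text{and}\quad f_*:=\sigma\dv'\bc(\nabla'h_*)+\mathcal F(y,\nabla'h_*)-\Lambda_0\quad\text{are }\ O(L^{-1}|\log(d+\ell)|).
\]
\end{lem}
\begin{proof}
The functions $\hat\theta_j-\Theta_j$ and their $z$-derivatives are $O(L^{-1}\log\frac{1+\ell}{t+\ell})$. This gives all claims except the bound on $f_*$, for which it suffices to treat $y\le\frac14$. There
\begin{equation}\label{inner}
\nabla'h_*=\bs+O(y),\qquad\bs:=(J_0\cot\hat\theta_0,\ \pd_zh_0(0,z)),\qquad c_1(\bs)=\cos\hat\theta_0 .
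\end{equation}
Expand $\dv'\bc(\nabla'h_*)=\bc'(\nabla'h_*):\nabla'^2h_*$. The part containing $\nabla'^2h_0$ is $\Lambda_0/\sigma$ up to an admissible error. The only other term that is not admissible contains $\pd_y^2(h_*-h_0)=\pd_ys_1$, and equals $\pd_y\cos\hat\theta_0+O(L^{-1})$. By \eqref{g}, $\sigma\pd_y\cos\hat\theta_0=-V_0\mathcal F_0(\bs)/(y+\ell)$, which cancels $\mathcal F(y,\nabla'h_*)$ up to $O(L^{-1})$.
\end{proof}

\paragraph{Weights.} For $(\xi,y)\in O$ let $r=\min\{\frac14,(\xi^2+d^2)^{1/2}\}$. With $\gamma\in(0,\frac14]$ to be fixed in Lemma \ref{lem:flow}, set
\[
\vt=\min\{(1+r/\ell)^\gamma,(4r)^{-\gamma},L^{1/2}\},\qquad\varpi(y)=\frac1{\vt(0,y)^2(d+\ell)} .
\]
Then $\vt\ge1$, $\vt=1$ where $r=\frac14$, and $|\nabla\vt|\le C\gamma\vt/(r+\ell)$. Furthermore,
\begin{equation}\label{varpi}
\int_0^1\varpi\,dy\le C,\qquad\varpi_0+|\log(d+\ell)|+\frac\ell{(d+\ell)^2}\le C\varpi\le\frac C{d+\ell}.
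\end{equation}
Let $\Y$ be $H^{1/2}(D)$ with the norm $\|\varphi\|_\Y^2=\|\varphi\|_{H^{1/2}}^2+\int_D\varpi\varphi^2$. We shall use
\begin{equation}\label{Y}
\|\varphi\|_\Y\le C\|\varphi\|_{H^{1/2}_{00}},\qquad\|\Lz^{1/2}\varphi\|_\Y+\sup_y|\Lz^{1/2}\varphi|_0\le C\|\varphi\|_{H^1},\qquad\|\varpi f\|_{\Y^*}\le\|\varpi^{1/2}f\| .
\end{equation}

\paragraph{States.} For $w$ on $O\times\T$ and $\varphi$ on $D$ put
\[
\|w\|_\eps=\eps^{-1}\|w\|_2+\|\nabla w\|_2,\qquad|\varphi|_\eps=\eps^{-1/2}\|\varphi\|_2+\eps^{1/2}\|\nabla'\varphi\|_2 .
\]
The latter controls $\|\varphi\|_\infty+\|\varphi\|_{H^{1/2\sharp}}$. A \emph{state} is a tuple $(k,\delta,w,\mu,\bu,\bo)$, where $k,\delta\in H^2(D)^\sharp$ have mean zero, the other entries lie in $H^1(O\times\T)^\sharp$, $w=0$ at $\xi=\pm R$, and
\begin{equation}\label{K}
\begin{gathered}
\|\nabla'k\|_{\Y^\sharp}\le K/L,\qquad\|\nabla'^2k\|_2\le1/\ell,\qquad\|w\|_\eps+|\nabla'\delta|_\eps\le K\tau,\\
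\|\mu\|_{H^{1\sharp}}\le1/\ell,\qquad\|(\bu,\bo)\|_{H^{1\sharp}}\le1,\qquad\|(\bu,\bo)\|_8\le L^{-3/4}.
\end{gathered}
\end{equation}
The states form a nonempty, bounded, closed, convex subset $\mathcal K$ of a Hilbert space.

To a state we associate $h_c=h_*+k$ and $h=h_c+\delta$. By \eqref{log1}, $\|\nabla'k\|_\infty\le C_KL^{-1/2}$. We identify $O\times\T$ with $\Omega$ through
\[
x=\xi+\chi(2\xi/R)h(y,z),
\]
which is uniformly bi-Lipschitz if $R\ge R_0\geq4$ and $R_0$ is large in terms of $\sup|h_0|$. All norms refer to the variables $(\xi,y,z)$. Integrals $\int_\Omega$ and the symbols $\nabla_h$, $\dv_h$ refer to the physical variables. The coefficients of $\nabla_h$ and the Jacobian are bounded in $\|\cdot\|_\infty$. For $|\xi|\le2$ the Jacobian is $1$, and $\nabla_h=\nabla_{\bs}$ with $\bs=\nabla'h$. The interface $\{\xi=0\}$ is identified with $D$. We set $N=(1,-\nabla'h)$ and $\phi_0=b\operatorname{sign}\xi$.

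Let $\bar f=(1-\eps^2\Delta')^{-1}f$, with Neumann conditions on $\pd D$. This operator preserves bounds and mean values, commutes with $\pd_z$, and satisfies
\begin{equation}\label{moll}
|f-\bar f|_\eps+|\eps\nabla'\bar f|_\eps\le C\eps^{1/2}\|\nabla'f\|_2 .
\end{equation}
Write $\bc=\bc(\nabla'h_c)$ and $a=(1+|\nabla'h_c|^2)^{-1/2}$, and let $\bm n=(a,-\bc)$, a unit vector. The phase field of the state is
\[
\phi=Q+P,\qquad Q=\phi_0+\chi(2\xi)\big(q(\bar a\xi/\eps)-\phi_0\big),\qquad P=w+w_b,\qquad w_b=\eps\lambda^{-2}\chi_\eps\mu,
\]
where $\chi_\eps=(1-\chi(d/\eps))(1-\chi((R-|\xi|)/\eps))$. The term $w_b$ is the response of the bulk phases to $\mu$. We have $Q-\phi_0=O(E)$, where $E=\exp(-c|\xi|/\eps)$ for a small fixed $c>0$.

Put $\mathsf P=|P|_\A+|P|_\A^2$. Apply the planar Sobolev and trace inequalities at scale $\eps$ to $w$, and at scale $1$ to $\mu$. This gives
\begin{equation}\label{P}
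\|\nabla P\|_2+\eps^{-1/2}\|\mathsf P\|_{L^4}+\eps^{-1}\|E^{1/2}\mathsf P\|_{L^2}+\eps^{-1/2}\sup_y\|\mathsf P(\cdot,y)\|_{L^2}\le C_K\tau ,
\end{equation}
and $\|P\|_p\le C_{K,p}\tau$ for all $p<\infty$. With $w_b$ in place of $P$, \eqref{P} holds with $C\tau$ on the right. Since $\|Ef\|_{L^2(O)}\le C\sqrt\eps\|f\|_{H^1(O)}$, we also have
\begin{equation}\label{thin}
\big\||\phi-\phi_0|_\A f\big\|_{L^2(O)}\le C\sqrt\eps\,\|f\|_{H^1(O)} .
\end{equation}
The viscosities will be evaluated at $\hat\phi=Q+P/\max\{1,|P|_\A\}$. This function is bounded in $\|\cdot\|_\infty$ and also satisfies \eqref{thin}.

\begin{lem}\label{lem:ext}
The slope $\nabla'h$ has an extension $\bS\in H^1(O\times\T)^\sharp$ with
\begin{equation}\label{mult}
\|\bS\|_\infty\le C,\qquad\big\||\nabla\bS|_\A f\big\|_{L^2(O)}\le C\|\nabla f\|_{L^2(O)}\quad\forall f\in H^1_0(O),
\end{equation}
where $C$ does not depend on $\gamma$. Moreover, $\|\vt\mathsf g\|_{L^2(O)}\le C$ for
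\[
\mathsf g:=1+|\nabla\bS|_\A+\frac{|\bS-\nabla'h|_\A}r+\frac\ell{(r+\ell)^2}.
\]
\end{lem}
\begin{proof}
Let $\Ext\varphi=\sum\varphi_{in}e^{-(i+\langle n\rangle)|\xi|}\cos(i\pi y)e^{inz}$, and set
\[
\bS=\bS_*+\bS_1,\qquad\bS_*=\nabla'h_*\Big(\frac{y+|\xi|}{1+2|\xi|},z\Big),\qquad\bS_1=\Ext\nabla'(k+\delta).
\]
Lemma \ref{lem:star} gives
\[
\nabla\bS_*=O\Big(1+\frac1{L(r+\ell)}\Big),\qquad\bS_*-\nabla'h_*=O\Big(|\xi|+\frac1L\log\frac{|\xi|+d+\ell}{d+\ell}\Big).
\]
The claims for $\bS_*$ follow from Hardy's inequality and $\vt\le\min\{L^{1/2},r^{-1/4}\}$.

By \eqref{K} and \eqref{log1} we have $\|\bS_1\|_\infty\le C_KL^{-1/2}$ and $\|\nabla\bS_1\|_2\le C_K/L$. The embedding $H^{1/2}\subset L^4$ on each half of $O$ gives $\|\nabla\bS_1\|_4\le C_K/\ell$. Now use H\"older's inequality with $p=L$, the bound $\|f\|_{L^p}\le C\sqrt p\,\|\nabla f\|_{L^2}$, and interpolation between $L^2$ and $L^4$. The constant in \eqref{mult} for $\bS_1$ is then at most $C_KL^{1/2}L^{-1}(L/\ell)^{4/L}\le1$. Hardy's inequality in $\xi$ bounds $(\bS_1-\bS_1|_{\xi=0})/\xi$ by $\nabla\bS_1$. Hence $\bS_1$ contributes at most $C_KL^{-1/2}$ to $\|\vt\mathsf g\|_{L^2}$.
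\end{proof}

\subsection{The flow and the force on the interface}
For $\psi\in H^1$ let $\|\psi\|_-=\sup\{\int_D\psi v:\ v\in H^1_0(O\times\T),\ \|\nabla v\|\le1\}$. Let $H=H^1_0\times H^1_0\times L^2\times H^1$, with elements $Y=(\bv,\bz,\pi,\psi)$ and norm
\[
\|Y\|_H^2=\|\nabla\bv\|^2+\|\nabla\bz\|^2+\|\pi\|^2+\ell^2\|\nabla\psi\|^2+\|\psi\|_-^2 .
\]
Let $\mathsf l(\pi)$ and $\mathsf l'(\psi)$ be the integrals of $\pi$ over $O\times\T$ and of $\psi$ over $D$ against the function $\chi(16\xi)\chi(16y-8)$. For $X=(\tilde\bu,\tilde\bo,\tilde p,\mu^\circ)$ define
\begin{align*}
\mathcal T(X,Y)={}&\mathcal E_{\hat\phi}(\tilde\bu,\tilde\bo;\bv,\bz)+\int_\Omega\big(\pi\dv_h\tilde\bu-\tilde p\dv_h\bv+m\nabla_h\mu^\circ\cdot\nabla_h\psi\big)\\
&+2b\int_D(\psi\tilde\bu-\mu^\circ\bv)\cdot N+\mathsf l(\tilde p)\mathsf l(\pi)+\mathsf l'(\mu^\circ)\mathsf l'(\psi).
\end{align*}
Given a state, we seek $X\in(u_E\bm e_1,\bm0,0,0)+H^\sharp$ such that, for all $Y\in H$,
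\begin{equation}\label{flow}
\mathcal T(X,Y)=\int_\Omega\rho\,(\bu\otimes\bu:\nabla_h\bv+\bu\otimes\bo:\nabla_h\bz)+(\phi-\phi_0)(\bu\cdot\nabla_h\psi-\bv\cdot\nabla_h\mu).
\end{equation}
The tests $(\pi,\psi)=(1,0)$ and $(\pi,\psi)=(b+\phi_0,1)$, together with $\int_0^1u_E=0$, show that $\mathsf l(\tilde p)=\mathsf l'(\mu^\circ)=0$. In particular $\dv_h\tilde\bu=0$.

\begin{lem}\label{lem:flow}
For a suitable $\gamma$, problem \eqref{flow} has a unique solution, and
\[
\|(\tilde\bu,\tilde\bo)\|_{H^{1\sharp}}\le CL^{-1/2},\qquad\|(\tilde\bu,\tilde\bo)\|_8\le C/L,\qquad\|\mu^\circ\|_{H^{1\sharp}}\le C/(\ell L).
\]
The function $f_1:=2b\mu^\circ|_D+\mathcal F(y,\nabla'h)$ satisfies $\|f_1\|_{\Y^{*\sharp}}\le C/L$ and $\|f_1\|_2\le C\ell^{-1/2}$.
\end{lem}
\begin{proof}
\emph{(i) Hardy inequalities.} We claim that
\begin{equation}\label{hardy}
\|(\bv,\bz)/r\|+\ell\|\psi/(r+\ell)\|+\ell^{1/2}\|\psi\|_{L^2(D)}\le C\|Y\|_H .
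\end{equation}
The first term is bounded by Hardy's inequality. For the third, take $v=\psi\chi(\xi/\ell)(1-\chi(d/\ell))$ in the definition of $\|\psi\|_-$, and use Poincar\'e's inequality at scale $\ell$ near the contact lines. This gives
\[
\|\psi\|_{L^2(D)}^2\le C\|\psi\|_-\big(\|\nabla\psi\|+\ell^{-1/2}\|\psi\|_{L^2(D)}\big)+C\ell\|\nabla\psi\|^2,
\]
as required. For the second, Poincar\'e's inequality on dyadic half annuli gives $\|\psi/(r+\ell)\|^2\le C\|\nabla\psi\|^2+C\int_D\psi^2/(d+\ell)$.

\emph{(ii) Invertibility on $H$.} By \eqref{mult}, $\bv\cdot(1,-\bS)$ is an extension of $\bv\cdot N$ whose $H^1_0$ norm is at most $C\|\nabla\bv\|$. So $\mathcal T$ is uniformly bounded on $H$. Let $X\in H$ and $\mathcal T(X,\cdot)=G$. The coupling terms are antisymmetric, so Korn's inequality yields
\[
\|\nabla\tilde\bu\|^2+\|\nabla\tilde\bo\|^2+\ell^2\|\nabla\mu^\circ\|^2+\mathsf l(\tilde p)^2+\mathsf l'(\mu^\circ)^2\le C\|G\|_{H^*}\|X\|_H .
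\]
Let $M=\|G\|_{H^*}+\|\nabla\tilde\bu\|+\|\nabla\tilde\bo\|$. The domains $\{\pm\xi>0\}$ are uniformly Lipschitz, so Ne\v cas' inequality holds in them with a uniform constant, see \cite{ADM}. Testing with $\bv$ supported in either domain gives constants $p_\pm$ with $\|\tilde p-p_\pm\|_{L^2(\pm\xi>0)}\le CM$. Testing with $\bv=v\bm e_1$ then gives $\|2b\mu^\circ-(p_+-p_-)\|_-\le CM$. The values $\mathsf l'(\mu^\circ)$ and $\mathsf l(\tilde p)$ control $p_+-p_-$ and then $p_\pm$. Hence $\|X\|_H\le C\|G\|_{H^*}$. The transposed form has the same structure, so $\mathcal T:H\to H^*$ is an isomorphism.

\emph{(iii) Invertibility on $H^\sharp$.} We verify \eqref{comm}. Only the surface terms need attention. Write $\int_D\mu^\circ v=\int\nabla\Xi\cdot\nabla v$ with $\Xi\in H^1_0$, so that $\|\nabla\Xi\|=\|\mu^\circ\|_-$ and $\|\nabla\pd_z\Xi\|=\|\pd_z\mu^\circ\|_-$. Then
\begin{align*}
\Big|\int_D\mu^\circ\bv\cdot\pd_zN\Big|&\le C\int_O\sup_z|\nabla\Xi|\,\big(|\nabla\bv|_0+|\bv|_0|\nabla\bS|_\A\big),\\
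\Big|\int_D\psi\tilde\bu\cdot\pd_zN\Big|&\le C\|\psi\|_-\Big\|\sup_z|\nabla\tilde\bu|+|\nabla\bS|_\A\sup_z|\tilde\bu|\Big\|_{L^2(O)} .
\end{align*}
Both are of the form \eqref{comm}, by \eqref{alg} and \eqref{mult}. Replacing $h$, $\bS$ and $\hat\phi$ by $th$, $t\bS$ and $t\hat\phi$ preserves all these bounds. By Lemma \ref{lem:comm}, $\mathcal T:H^\sharp\to H^{*\sharp}$ is uniformly invertible, and \eqref{flow} is uniquely solvable.

The form $\mathcal T(\vt^{-1}X,\vt Y)$ differs from $\mathcal T(X,Y)$ only by terms in which a gradient of a velocity, a micro-rotation or a chemical potential is replaced by that function times $\nabla\log\vt$. By \eqref{hardy} the difference has norm at most $C\gamma$ as an operator $H^\sharp\to H^{*\sharp}$. We fix $\gamma$ so small that a Neumann series applies. Then
\begin{equation}\label{weighted}
\|\vt X\|_{H^\sharp}\le C\|\mathcal T(X,\vt\,\cdot)\|_{H^{*\sharp}}\qquad\forall X\in H^\sharp .
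\end{equation}

\emph{(iv) Approximate solution.} Let $\chi_j$ equal $\chi(8r)(1-\chi(r/\ell))$ for $y_j<\frac12$ and zero elsewhere. Evaluating the functions of Lemma \ref{lem:wedge} at $\bs=\bS(\xi,y,z)$, define $X^a$ by $\bo^a=\bm0$ and
\[
\bu^a=u_E\bm e_1+\sum_jV_j\chi_j(\bm U_j-\bm e_1),\qquad p^a=\sum_jV_j\chi_j\Pi_j,\qquad2b\mu^a=-\sum_jV_j\chi_j\frac{\mathcal F_j(\bS)}r .
\]
Then $X-X^a\in H^\sharp$, $\mathsf l(p^a)=\mathsf l'(\mu^a)=0$ and $\bu^a=O(1/L)$. By homogeneity,
\[
\nabla_h\bu^a=\sum_jV_j\chi_j(\nabla_{\bs}\bm U_j)|_{\bs=\bS}+O(\mathsf g/L),\qquad\dv_h\bu^a=O(\mathsf g/L),\qquad\ell\nabla\mu^a=O(\mathsf g/L).
\]
We claim that $\|\mathcal T(X^a,\vt\,\cdot)\|_{H^{*\sharp}}\le C/L$. By Lemma \ref{lem:ext} and \eqref{hardy}, any $O(\mathsf g/L)$ term is admissible if it multiplies $\nabla(\vt\bv)$, $\vt\bv/r$, $\vt\bz/r$, $\vt\pi$ or $\ell\nabla(\vt\psi)$. This covers the terms with $\dv_h\bu^a$ and $\nabla\mu^a$. It also covers the coupling to $\bz$, since $\nabla\bu^a=O(\mathsf g/(Lr))$. Replacing $\hat\phi$ by $\phi_0$ in the viscosities costs an admissible term, plus at most $CL^{-1/2}\sqrt\eps/\ell\ll1/L$ by \eqref{thin}.

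The viscous and pressure terms are therefore $\sum_jV_j\int\chi_j\Sigma_j:\nabla_{\bS}(\vt\bv)$ up to admissible terms. Integrate by parts in $\{\pm\xi>0\}$. The bulk terms would vanish for frozen $\bS$ and $\chi_j$, so they are $O(\mathsf g/(Lr))$ times $\vt\bv$. Since $\bS=\nabla'h$ on $D$, Lemma \ref{lem:wedge} shows that the surface term equals $2b\int_D\mu^a\vt\bv\cdot N$. It cancels the coupling term exactly.

Finally, on $D$ we have
\[
\bu^a\cdot N=\Big[u_E-\sum_jV_j\chi(8y_j)\Big]+\sum_jV_j\chi(y_j/\ell).
\]
The bracket times $\vt$ is bounded by $C/L$ in $H^1_0(0,1)$, so it pairs with $\|\psi\|_-$. The last sum contributes at most $CL^{-1}\ell^{1/2}\|\psi\|_{L^2(D)}$. This proves the claim.

\emph{(v) Conclusion.} By \eqref{K}, \eqref{thin} and $\|\vt\|_{L^4}\le C$, the right-hand side of \eqref{flow}, tested with $\vt Y$, has norm at most $C(L^{-3/2}+L^{1/2}\tau)$. So \eqref{weighted} gives
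\[
\|\vt(X-X^a)\|_{H^\sharp}\le C/L .
\]
With \eqref{hardy} this implies the bounds on $\tilde\bu$, $\tilde\bo$ and $\mu^\circ$. On $D$ we have $2b\mu^a+\mathcal F(y,\nabla'h)=O(L^{-1}(1+\ell(d+\ell)^{-2}))$, which obeys both bounds claimed for $f_1$. The trace of $\mu'=\mu^\circ-\mu^a$ satisfies $\|\mu'\|_2\le CL^{-1}\ell^{-1/2}$.

It remains to bound $\mu'$ in $\Y^{*\sharp}$. For $\varphi\in\Y$ put $v=\vt^{-1}\chi(4\xi/d)(1-\chi(d/\ell))\Ext\varphi$. Then $v\in H^1_0$. The trace inequality in $\xi$ at scale $d$ gives $\|\nabla v\|^2\le C\|\nabla\Ext\varphi\|^2+C\int_D\varpi\varphi^2$. Since $\varpi\simeq1/\ell$ for $d\le2\ell$,
\[
\Big|\int_D\mu'\varphi\Big|\le\|\vt\mu'\|_-\|\nabla v\|+\int_{\{d\le2\ell\}}|\mu'\varphi|\le\frac CL\|\varphi\|_\Y .
\]
The same argument applies to $\pd_z\mu'$.
\end{proof}

\subsection{The linearised equation for the interface}
Let $\mathsf A=\sigma\bc'(\nabla'h_*)$, a symmetric and uniformly positive matrix, and let $\bm b=\pd_{\bs}\mathcal F(y,\nabla'h_*)$. Together with all their $z$-derivatives, $\mathsf A=O(1)$, $\pd_y\mathsf A=O(\varpi_0)$ and $\bm b=O(L^{-1}(d+\ell)^{-1})$. Note that $\int_0^1|\bm b|\,dy$ is bounded but not small.

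\begin{lem}\label{lem:surf}
For $f\in L^2(D)^\sharp$ and $\bG\in H^1(D)^\sharp$ there is a unique pair $(k,\Lambda)\in H^2(D)^\sharp\times\R$ with $\int_Dk=0$ and
\begin{equation}\label{surf}
\dv'(\mathsf A\nabla'k+\bG)+\bm b\cdot\nabla'k=\Lambda+f\ \text{ in }D,\qquad(\mathsf A\nabla'k+\bG)_1=0\ \text{ on }\pd D .
\end{equation}
With $M=\|f\|_{\Y^{*\sharp}}+\|\bG\|_{\Y^\sharp}$ it satisfies
\[
\|\nabla'k\|_{\Y^\sharp}+|\Lambda|\le CM,\qquad\|\nabla'^2k\|_2\le C\big(\|f\|_2+\|\nabla'\bG\|_2+\ell^{-1/2}M\big).
\]
\end{lem}
\begin{proof}
\emph{(i) An integrating factor.} Let $\mathsf I=\exp\int_{1/2}^yb_1/\mathsf A_{11}\,dy$. Together with all their $z$-derivatives, $\mathsf I^{\pm1}=O(1)$ and $\pd_y\mathsf I=O(\varpi_0)$. Any function $\mathsf m$ with these bounds acts boundedly by multiplication on $\Y^\sharp$ and $\Y^{*\sharp}$, because
\[
\int_0^1\frac{|\mathsf m(y)-\mathsf m(y')|_\A^2}{|y-y'|^2}\,dy'\le C\varpi_0(y).
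\]
Multiplying \eqref{surf} by $\mathsf I$ gives
\begin{equation}\label{surf2}
\dv'\bm Q+\hat{\bm b}\cdot\nabla'k=\mathsf I\Lambda+\hat f,\qquad\bm Q=\mathsf I(\mathsf A\nabla'k+\bG),\qquad Q_1|_{\pd D}=0,
\end{equation}
with $\hat{\bm b}=\mathsf I\bm b-\mathsf A\nabla'\mathsf I$ and $\hat f=\mathsf If+\bG\cdot\nabla'\mathsf I$. By \eqref{Y}, $\|\hat f\|_{\Y^{*\sharp}}\le CM$. The gain is that $\hat b_1=-\mathsf A_{12}\pd_z\mathsf I=O(1)$, while $\hat b_2=O(\varpi_0)$.

\emph{(ii) Solvability in $H^1$.} Let $\mathcal B(k,\varphi)=\int_D\mathsf I\mathsf A\nabla'k\cdot\nabla'\varphi-\varphi\,\hat{\bm b}\cdot\nabla'k$. For each $y$,
\[
\Big|\int_\T\hat b_2\,\pd_zk\,\varphi\Big|\le C\varpi_0|\Lz^{1/2}k|_0|\Lz^{1/2}\varphi|_0,\qquad\Big|\int_\T\hat b_2\,\pd_zk\,k\Big|\le C\varpi_0|k|_0^2 .
\]
Since $\int\varpi_0\le C$ and $\sup_y|k|_0^2\le C\|k\|\|k\|_{H^1}$, the form $\mathcal B$ is uniformly bounded on $H^1$ and obeys a uniform G\aa rding inequality. So $(k,\Lambda)\mapsto\mathcal B(k,\cdot)+\Lambda\int_D\mathsf I\,\cdot\,$ is a Fredholm operator of index zero from $\{k\in H^1:\int k=0\}\times\R$ to $(H^1)^*$.

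We claim that it is bounded below uniformly for small $\eps$. Otherwise there are $\eps\to0$ and pairs with $\|k\|_{H^1}+|\Lambda|=1$ whose images tend to zero. Along a subsequence $\Lambda$ converges, and $k$ converges weakly in $H^1$ and strongly in $C([0,1];L^2(\T))$. Away from the walls $\mathsf I\to1$ and $\hat{\bm b}\to0$, with all $z$-derivatives. The integrals of $\hat b_2$ over $\{y_j<\frac12\}$ converge in $C^\infty(\T)$ to functions $\beta_j$. Integrating the term with $\hat b_2$ by parts in $z$, we find that the limit satisfies, for smooth $\varphi$,
\[
\int_D\sigma\bc'(\nabla'h_0)\nabla'k\cdot\nabla'\varphi+\Lambda\varphi=-\sum_j\int_{\{y=j\}}k\,\pd_z(\beta_j\varphi)\,dz .
\]
This is a homogeneous oblique derivative problem for $\dv'(\sigma\bc'(\nabla'h_0)\nabla'k)=\Lambda$ with smooth coefficients, so $k$ is smooth. Apply the strong maximum principle and Hopf's lemma to $k$ if $\Lambda\ge0$, and to $-k$ otherwise. It follows that $k$ is constant, so $k=0$ and $\Lambda=0$. G\aa rding's inequality now gives $k\to0$ in $H^1$, a contradiction.

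\emph{(iii) Tangential regularity.} The $z$-derivatives of the coefficients obey the same bounds as the coefficients. By difference quotients and interpolation, $\|\Lz^sk\|_{H^1}$ is bounded by the $(H^1)^*$ norm of $\Lz^s$ applied to the data, for $0\le s\le2$. Taking $s=3/2$ and using \eqref{Y},
\begin{equation}\label{tang}
\|\Lz^{1/2}\nabla'k\|_2+\|\pd_zk\|_{\Y^\sharp}+|\Lambda|\le CM .
\end{equation}
Taking $s=2$, and using $\varpi_0^2\le C\varpi/\ell$, we obtain the second estimate of the lemma for $\nabla'\pd_zk$. By \eqref{surf},
\[
\|\pd_y^2k\|_2\le C\big(\|\nabla'\pd_zk\|_2+\|f\|_2+\|\nabla'\bG\|_2+|\Lambda|+\ell^{-1/2}\|\nabla'k\|_{\Y^\sharp}\big).
\]
So it only remains to bound $\pd_yk$ in $\Y^\sharp$.

\emph{(iv) Normal regularity.} We show that
\begin{equation}\label{normal}
\|u\|_\Y\le C\big(\|\Lz^{1/2}u\|+\|\pd_yu\|_{\Y^*}\big)\qquad\forall u\in H^1_0(D).
\end{equation}
The inequality $i\le2i^2/(i+\langle n\rangle)+\langle n\rangle$ implies, for every $\varphi\in H^1(D)$,
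\begin{equation}\label{cosine}
\|\varphi\|_{H^{1/2}}\le C\big(\|\Lz^{1/2}\varphi\|+\|\pd_y\varphi\|_{(H^{1/2}_{00})^*}\big).
\end{equation}
By \eqref{Y} this bounds $\|u\|_{H^{1/2}}$. Next let $\varphi$ solve $-\pd_y\varphi+\Lz\varphi=\varpi u$ with $\varphi|_{y=1}=0$. The energy estimate for this equation gives
\[
\sup_y|\varphi|_0+\|\Lz^{1/2}\varphi\|\le C\int_0^1\varpi|u|_0\,dy\le C\|\varpi^{1/2}u\| .
\]
Then \eqref{cosine} and \eqref{Y} give $\|\varphi\|_\Y\le C\|\varpi^{1/2}u\|$. The identity $\int_D\varpi u^2=\int_D\pd_yu\,\varphi+\varphi\Lz u$ now proves \eqref{normal}.

By \eqref{surf2} and \eqref{tang}, both $\|\Lz^{1/2}\bm Q\|_2$ and $\|\pd_yQ_1\|_{\Y^{*\sharp}}$ are at most $CM$. Applying \eqref{normal} to $Q_1$ and $\pd_zQ_1$ gives $\|Q_1\|_{\Y^\sharp}\le CM$. Finally, $\mathsf A_{11}\pd_yk=Q_1/\mathsf I-\mathsf A_{12}\pd_zk-G_1$.
\end{proof}

\subsection{The diffuse profile}
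For a state define
\[
\mathcal R(\phi)=\eps\nabla_h\phi-B(\phi)\bm n,\qquad\mathcal Dw=\eps\nabla_hw-B'(Q)w\bm n,\qquad Z=\bar aB(Q).
\]
We abbreviate $\mathcal R=\mathcal R(\phi)$. Suppose that $\theta_j(\nabla'h_c)=\theta_j^Y$ at $y=j$, that is, $\bm n\cdot\bm\nu=\cos\theta^Y_j$ on $\Gamma_j$. Since $|\bm n|=1$ and $\dv_h\bm n=-\dv'\bc$, an integration by parts shows that \eqref{w3} is equivalent to
\begin{equation}\label{phase}
\int_\Omega\mathcal R\cdot\mathcal D\psi=\int_\Omega\Big[(B'(\phi)-B'(Q))\,\bm n\cdot\mathcal R+\eps\mu-\eps B(\phi)\dv'\bc\Big]\psi .
\end{equation}

Let $\varkappa(y)=\eps+|a-\bar a|_\A+\eps|\nabla'\bar a|_\A$. We have $\|\nabla'^2h_c\|_2\le C/\ell$, so \eqref{moll} gives $\eps^{-1/2}\|\varkappa\|_{L^2}+\|\varkappa\|_{L^\infty}\le C\tau$. Differentiating $Q$, we find
\begin{equation}\label{RQ}
\mathcal R(Q)=-Z\nabla'\delta+O(\varkappa E),\qquad\mathcal DZ=\eps B(Q)\nabla'\bar a+\bar aB'(Q)\mathcal R(Q)=O\big((\varkappa+|\nabla'\delta|_\A)E\big).
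\end{equation}
The cut-off in $Q$ produces only exponentially small terms, which are absorbed by $\eps E$.

Let $\mathbb V$ be the space of $H^1$ functions that vanish at $\xi=\pm R$, and put
\[
\mathbb V_\perp=\Big\{\psi\in\mathbb V:\int\psi\,\chi(\xi/\eps)\,d\xi=0\ \text{ on }D\Big\}.
\]
Every element of $\mathbb V$ is uniquely of the form $\psi+\varphi Z$ with $\psi\in\mathbb V_\perp$ and $\varphi\in H^1(D)$. For such a pair set $\mathcal G(\psi,\varphi)=\mathcal D\psi+\eps Z\nabla'\varphi$. Decompose $w=w_\perp+\zeta Z$; then $\|\zeta\|_\infty\le C_K\tau$. Taylor's formula and \eqref{RQ} give
\begin{equation}\label{split}
\mathcal R=\mathcal G(w_\perp,\zeta-\delta/\eps)+\mathcal Dw_b+\mathcal R_1,\qquad\mathcal R_1=\zeta\mathcal DZ+O(\varkappa E+\mathsf P^2).
\end{equation}
We seek $(\tilde w_\perp,\varsigma)\in\mathbb V_\perp\times H^1(D)$ with $\int_D\varsigma=0$ such that
\begin{equation}\label{prof}
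\int_\Omega\big(\mathcal G(\tilde w_\perp,\varsigma)+\mathcal Dw_b+\mathcal R_1\big)\cdot\mathcal G(\psi,\varphi)=\text{the right-hand side of \eqref{phase}}
\end{equation}
for all $(\psi,\varphi)\in\mathbb V_\perp\times H^1(D)$. We then put
\[
\tilde w=\tilde w_\perp+(\varsigma-\bar\varsigma)Z,\qquad\tilde\delta=-\eps\bar\varsigma .
\]
Thus the slowly varying part of $\varsigma$ moves the interface, and the rest stays in the profile.

The remaining part of \eqref{phase} will be absorbed into the equation for $h_c$ through the function
\begin{multline}\label{f2}
f_2=\Big(\frac1\eps\int\mu Z\,d\xi-2b\mu|_D\Big)+\Big(\sigma-\frac1\eps\int B(\phi)Z\,d\xi\Big)\dv'\bc\\
-\frac1{\eps^2}\int\mathcal R\cdot\big(\mathcal DZ+(B'(Q)-B'(\phi))Z\bm n\big)\,d\xi .
\end{multline}

\begin{lem}\label{lem:prof}
Problem \eqref{prof} has a unique solution, and $\|\tilde w\|_\eps+|\nabla'\tilde\delta|_\eps\le C\tau$. Moreover, $\|f_2\|_{\Y^{*\sharp}}\le C_KL^{1/2}\tau$ and $\|f_2\|_2\le C_K\tau/\ell$.
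\end{lem}
\begin{proof}
\emph{(i) Coercivity.} Let $\mathsf N=\eps^{-1}\|\psi\|+\|\nabla\psi\|+\eps^{1/2}\|\nabla'\varphi\|$. We claim that $\|\mathcal G(\psi,\varphi)\|\simeq\eps\mathsf N$. The upper bound is clear. The first component of $\mathcal G$ is $\eps\pd_x\psi-aB'(Q)\psi$, and $\pm B'(Q)\le-\lambda/2$ for $\pm\xi\ge C\eps$. Solve this ordinary differential equation outwards from $\xi=0$. The variation of constants kernel is bounded by $C\eps^{-1}e^{-c|\xi-\xi'|/\eps}$. The homogeneous solution is positive, so the constraint in $\mathbb V_\perp$ determines its coefficient. Hence $\|\psi\|+\eps\|\pd_\xi\psi\|\le C\|\mathcal G\|$.

The other two components then bound $\eps\|\nabla'\psi+Z\nabla'\varphi\|$. Since $\int\nabla'\psi\,\chi(\xi/\eps)\,d\xi=0$, integrating against $\chi(\xi/\eps)$ bounds $\eps^{3/2}\|\nabla'\varphi\|$, and then $\eps\|\nabla'\psi\|$. This proves the claim.

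The space $\mathbb V_\perp$ is translation invariant. The coefficients of $\mathcal G$ are $O(1)$, and those multiplying $\nabla'\varphi$ are $O(E)$. So Lemma \ref{lem:comm} applies to the convex combinations of $\eps^{-2}\int_\Omega\mathcal G\cdot\mathcal G$ with a translation invariant inner product whose norm is equivalent to $\mathsf N$.

\emph{(ii) The data.} We show that the data in \eqref{prof}, and their $z$-derivatives, are bounded by $C\eps^2\tau\mathsf N$. By \eqref{P}, \eqref{RQ} and \eqref{split}, $\|\mathcal R_1\|_2\le C\eps\tau+C_K\eps\tau^2$. We also have
\[
B'(\phi)-B'(Q)=O(\mathsf P),\qquad\mathcal R=O\big(\eps|\nabla P|_\A+\mathsf P+(\varkappa+|\nabla'\delta|_\A)E\big),\qquad\big\||\psi|_0\big\|_{L^4}\le C\eps^{1/2}\mathsf N .
\]
Hence the term with $\bm n\cdot\mathcal R$ contributes at most $C_K\eps^2\tau^2\mathsf N$. Since $B(\phi)=O(E+\mathsf P)$, the term with $\dv'\bc$ contributes at most $C\eps\cdot\eps^{1/2}\ell^{-1}\|\psi\|\le C\eps^2\tau\mathsf N$.

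For the terms with $w_b$, the bound $\|E^{1/2}\mathcal Dw_b\|_2\le C\eps\tau$ handles the product with $\eps Z\nabla'\varphi$. As $w_b$ vanishes on $\pd\Omega$,
\[
\int_\Omega\mathcal Dw_b\cdot\mathcal D\psi-\eps\mu\psi=\int_\Omega\eps\nabla_hw_b\cdot\mathcal D\psi+\Big[B'(Q)^2w_b-\eps\mu+\eps\dv_h(B'(Q)w_b\bm n)\Big]\psi .
\]
Here $B'(Q)^2w_b-\eps\mu=O(\eps(E+1-\chi_\eps)|\mu|_\A)$. This is concentrated in layers of width $\eps$, so its norm is at most $C\eps^{3/2}\|\mu\|_{H^{1\sharp}}\le C\eps\tau$. The divergence term obeys the same bound, by \eqref{P} for $w_b$, $\eps\nabla Q=O(E)$ and $\|\dv'\bc\|_2\le C/\ell$.

We conclude that $\|\tilde w_\perp\|_\eps+\eps^{1/2}\|\nabla'\varsigma\|_2\le C\tau$. The first claim follows from \eqref{moll} and $\|\varphi Z\|_\eps\le C|\varphi|_\eps$.

\emph{(iii) The function $f_2$.} We have $\eps^{-1}\int Z\,d\xi=2b+O(\eps)$ and $\eps^{-1}\int B(Q)Z\,d\xi=\sigma+O(\eps)$. So the first bracket in \eqref{f2} has $\|\cdot\|_2$ norm at most $C\eps^{1/2}\|\mu\|_{H^{1\sharp}}\le C\tau$. The other two terms are $O(\mathsf r\,\mathsf s)$, where
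\[
\mathsf r=|\dv'\bc|_\A+\eps^{-3/2}\Big(\int E|\mathcal R|_\A^2\,d\xi\Big)^{1/2},\qquad\mathsf s=\varkappa+|\nabla'\delta|_\A+\eps^{-1/2}\Big(\int E\mathsf P^2d\xi\Big)^{1/2}.
\]
By \eqref{P}, $\|\mathsf r\|_{L^2}\le C_K/\ell$, $\|\mathsf s\|_{L^2}\le C_K\eps^{1/2}\tau$ and $\|\mathsf s\|_{L^\infty}\le C_K\tau$. Thus $\|\mathsf{rs}\|_{L^1}\le C_K\tau^2$ and $\|\mathsf{rs}\|_{L^2}\le C_K\tau/\ell$. Now apply \eqref{log2}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
\paragraph{The fixed point map.} Given a state, Lemma \ref{lem:flow} provides $\tilde\bu,\tilde\bo,\mu^\circ,f_1$, and Lemma \ref{lem:prof} provides $\tilde w,\tilde\delta,f_2$. Let $(\tilde k,\Lambda)$ solve \eqref{surf} with
\begin{align*}
\bG&=\sigma\bc(\nabla'h_c)-\sigma\bc(\nabla'h_*)-\mathsf A\nabla'k,\\
f&=f_1+f_2-f_*-\big[\mathcal F(y,\nabla'h)-\mathcal F(y,\nabla'h_*)-\bm b\cdot\nabla'k\big],
\end{align*}
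and put $\tilde\mu=\mu^\circ+(\Lambda_0+\Lambda)/(2b)$.

The function $\bG$ is quadratic in $\nabla'k$. Replacing $\nabla'h_*$ by $\bS_*$ and $\nabla'k$ by $\bS_k=\Ext\nabla'k$ extends it to a function with gradient $O(|\bS_k|_\A|\nabla\bS_k|_\A+|\bS_k|_\A^2|\nabla\bS_*|_\A)$. Hence
\[
\|\bG\|_{\Y^\sharp}\le C_KL^{-3/2},\qquad\|\nabla'\bG\|_2\le C_KL^{-1/2}/\ell .
\]
The bracket in $f$ is $O(\varpi(|\nabla'k|_\A^2+|\nabla'\delta|_\A))$, and $f_*=O(\varpi/L)$ by \eqref{varpi}. Using \eqref{Y} and Lemmas \ref{lem:flow} and \ref{lem:prof}, we get
\[
\|f\|_{\Y^{*\sharp}}\le C/L+C_K(L^{-3/2}+L^{1/2}\tau),\qquad\|f\|_2\le C\ell^{-1/2}+C_K\tau/\ell .
\]
For small $\eps$, Lemma \ref{lem:surf} then gives $\|\nabla'\tilde k\|_{\Y^\sharp}+|\Lambda|\le C/L$ and $\|\nabla'^2\tilde k\|_2\le1/\ell$. We fix $K$ larger than this constant $C$ and the constant $C$ of Lemma \ref{lem:prof}. For small $\eps$ the new tuple $(\tilde k,\tilde\delta,\tilde w,\tilde\mu,\tilde\bu,\tilde\bo)$ satisfies \eqref{K}, so we have defined a map $\mathcal K\to\mathcal K$.

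\paragraph{Continuity.} Fix $\eps$ and let a sequence of states converge weakly. By compact embeddings, $\nabla'k$, $\nabla'\delta$, $\bar a$ and $\nabla'\bar a$ converge uniformly. The functions $w,\mu,\bu,\bo$ converge in every $L^p$ with $p<\infty$, and their $z$-derivatives converge in $L^2$. Thus the coefficients of \eqref{flow} and \eqref{prof}, including $\hat\phi$, converge boundedly and almost everywhere along a subsequence. The coefficients of \eqref{surf} and all test spaces do not depend on the state.

Each term in the data of the three problems contains at most one factor that converges only weakly, namely $\nabla P$, $\nabla\mu$, $\dv'\bc$ or a derivative of the cut-off function $w_b$, and its other factors converge strongly. The solutions are bounded, so we may pass to the limit in the three linear problems. By uniqueness the map is weakly sequentially continuous. The set $\mathcal K$ is weakly compact, convex and weakly metrisable, so the Schauder--Tychonoff theorem provides a fixed point.

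\paragraph{The fixed point is a solution.} At a fixed point $\dv_h\bu=0$, and $\mu-\mu^\circ$ is constant. The field $(\phi-\phi_0)\bu$ has zero normal component on $\pd\Omega$, so
\[
\int_\Omega\psi\,\bu\cdot\nabla_h\phi=2b\int_D\psi\,\bu\cdot N-\int_\Omega(\phi-\phi_0)\bu\cdot\nabla_h\psi .
\]
The same identity holds with $(\mu,\bv)$ in place of $(\psi,\bu)$ for solenoidal $\bv\in H^1_0$, and $\int_D\bv\cdot N=0$ for such $\bv$. So \eqref{flow} gives \eqref{w2}, and it gives \eqref{w1} with $\hat\phi$ in the viscosities.

Next, \eqref{surf} and Lemma \ref{lem:star} give
\begin{equation}\label{GT}
\sigma\dv'\bc=2b\mu|_D+f_2\ \text{ in }D,\qquad\theta_j(\nabla'h_c)=\theta_j^Y\ \text{ at }y=j .
\end{equation}
We also have $w_\perp=\tilde w_\perp$ and $\zeta-\delta/\eps=\varsigma$. By \eqref{split}, the first factor on the left of \eqref{prof} is therefore $\mathcal R$. Taking $\varphi=0$ in \eqref{prof} shows that \eqref{phase} holds for $\psi\in\mathbb V_\perp$. Taking $\psi=0$ shows that $\int_\Omega\mathcal R\cdot Z\nabla'\varphi=0$ for all $\varphi\in H^1(D)$. Since $\mathcal D(\varphi Z)=\eps Z\nabla'\varphi+\varphi\mathcal DZ$, equation \eqref{phase} for the test functions $\varphi Z$ reduces, by \eqref{f2}, to the first equation in \eqref{GT}. Hence \eqref{phase} holds on all of $\mathbb V$, and \eqref{w3} follows.

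\paragraph{Removing the modifications.} By \eqref{w3}, $-\eps^2\Delta\phi=\eps\mu-F'(\phi)$ in $\Omega$, with right-hand side bounded in $L^6$. Reflect $\phi\mp b$ oddly across $x=\pm R$, where the Neumann datum $\cos\theta_j^YB(\phi)$ vanishes. The $W^{2,p}$ estimate for the Neumann problem, first with $p=2$ and then with $p=6$, bounds $\phi$ in $C^{1,1/2}(\overline\Omega)$ by a fixed power of $1/\eps$. The functions $\nabla'h$ and $\nabla'\bar a$ obey such a bound in $C^{1/2}([0,1];\A)$.

In the flattened variables $\pd_z$ acts on $\phi$ as $\pd_z+\chi(2\xi/R)\,\pd_zh\,\pd_x$. Therefore $P=\phi-Q$ is bounded in $C^{1/2}(\overline O;\A)$ by a fixed power of $1/\eps$. Interpolating with $\|P\|_p\le C_p\tau$ for a large $p$ gives $\|P\|_\infty\le\tau^{1/2}$ for small $\eps$. Thus $\hat\phi=\phi$, and $\phi$ takes values where $B$ was not modified. We have obtained a weak solution in the sense of Definition \ref{def:weak}.

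\paragraph{The estimates.} We have $\bar a=(1+|\nabla'h|^2)^{-1/2}+O(\tau)$, and $\xi=x-h$ near the interface. So the bound on $P$ gives the first estimate in \eqref{t1}. The second follows from $h-h_0=(h_*-h_0)+k+\delta$, Lemma \ref{lem:star} and \eqref{K}. Finally, $\nabla'h=\nabla'h_*+O(L^{-1/2})$. By \eqref{inner} and its analogue at the upper wall,
\[
\theta_j(\nabla'h)=\hat\theta_j(y_j,z)+O(y_j+L^{-1/2}),\qquad\pd_zh(j,z)=\pd_zh_0(j,z)+O(L^{-1/2}).
\]
The definition of $\hat\theta_j$ now gives \eqref{t2}. This completes the proof of Theorem \ref{thm:main}. \qed

\end{document}
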